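\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Euc}{\mathrm{Euc}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\cE}{\mathcal{E}}

\title{Uniform Estimates and Bubbles for Conical K\"ahler--Einstein Metrics Along Degenerating Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conical K\"ahler--Einstein metrics are compared with explicit models, with constants that stay bounded while the cone divisor degenerates. The estimates cover generic degenerations to a multiple hypersurface, generic smoothings of cusps in the unstable range of angles, and collisions of disjoint sheets. As a consequence, the bubble formed by the curves $w^2=z^3+tz$ for $5/6<\beta<1$ is a Calabi--Yau metric on $\C^2$ with cone angle $2\pi\beta$ along a parabola and with tangent cone $\C\times\C_{2\beta-1}$ at infinity. This confirms an expectation of de Borbon and Spotti. The proof rests on a Bochner inequality for approximately holomorphic sections, and uses no curvature bound for the models.
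\end{abstract}

\maketitle

\section{Introduction}

K\"ahler--Einstein metrics with cone singularities along a fixed divisor are well understood. They are quasi-isometric to the standard flat cone when the divisor is smooth (Jeffres, Mazzeo and Rubinstein \cite{JMR}, Yao \cite{Y}) or has simple normal crossings (Guenancia and P\u{a}un \cite{GP}, Datar and Song \cite{DS}). The constants in these results depend on the divisor. In moduli problems the divisor becomes singular or non-reduced, and the metrics then form bubbles.

A general theory of bubbles was developed by Sun \cite{Su} and, on the algebraic side, by Odaka \cite{Od}. Karmakar \cite{Ka} has recently studied limits of cone metrics. De Borbon and Spotti \cite{dBS} determined the bubbles formed by colliding cone points of flat surfaces. In complex dimension two they considered the curves $w^2=z^3+tz$, which degenerate to a cusp. For angles in the unstable range they predicted that the bubble is a Calabi--Yau metric on $\C^2$ with cone singularities along a parabola, whose tangent cone at infinity splits off a factor $\C$ \cite[Expectation 2]{dBS}. This paper proves that prediction, by way of a pointwise estimate valid in all dimensions and at all scales.

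Fix a compact K\"ahler manifold $(X,\omega_0)$ of dimension $n\ge2$ and a number $\lambda\in\mathbb R$. Let $\Delta=\sum(1-\beta_i)D_i$, with $0<\beta_i<1$, have simple normal crossing support $D$. A \emph{conical K\"ahler--Einstein metric} is a current $\omega=\omega_0+\ddb\varphi$ with bounded potential, smooth off $D$ and quasi-isometric to the standard cone near $D$, with $\Ric\omega=\lambda\omega+2\pi[\Delta]$. It satisfies
\[
\omega^n=c\,e^{-\lambda\varphi-\psi}\omega_0^n,\qquad \ddb\psi=2\pi[\Delta]+\lambda\omega_0-\Ric\omega_0,\qquad \sup\varphi=\sup\psi=0 .
\]
We assume throughout that, for some constant $A$,
\begin{equation}\tag{H}
\|e^{-\psi}\|_{L^{1+1/A}(\omega_0^n)}\le A,\qquad \|\varphi\|_{L^\infty}\le A .
\end{equation}
The first bound is uniform along a family converging to a klt divisor \cite{DK}. For $\lambda\le0$ it implies the second \cite{Ko}. For $\lambda>0$ the second bound is an additional hypothesis.

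We work in holomorphic charts $U_4$, where $U_a=\{(z,w)\in\C^{n-1}\times\C:|z|<a,\ |w|<a\}$, in which $A^{-1}\omega_{\Euc}\le\omega_0\le A\omega_{\Euc}$. We write $\nabla g$ for the vector of partial derivatives of a function $g(z)$, and $\C_\gamma$ for the flat cone of angle $2\pi\gamma$. The notation $\alpha\approx\alpha'$ means $C^{-1}\alpha\le\alpha'\le C\alpha$.

\begin{thm}\label{main}
Let $k\ge2$, $1-\frac1k<\beta<1$, $\nu=k(1-\beta)$, $\gamma=1-\nu$ and $p>k/\gamma$. Suppose that on $U_4$ the divisor $\Delta$ is $(1-\beta)$ times the smooth hypersurface
\[
F:=w^k-g(z)=0,
\]
where $|g|\le A$ and, for all $z,z'$,
\begin{equation}\tag{$*$}
|g(z')|\le A\big(|g(z)|+|z'-z|\,|\nabla g(z)|+|z'-z|^p\big).
\end{equation}
Put $h=|w|+|g|^{1/k}+|\nabla g|^{1/(k-\gamma)}$. Then on $U_2\setminus D$
\[
\omega\approx\Omega:=\omega_{\Euc}+h^{-2\nu}\,i\,dw\wedge d\bar w+h^{2-2k}|F|^{2\beta-2}\,i\,dF\wedge d\bar F ,
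\]
with a constant depending only on $X,\omega_0,\lambda,A,k,\beta,p$.
\end{thm}

Condition $(*)$ holds uniformly in $t$ for $g=tz_1$, which describes a generic degeneration to a multiple hypersurface. It also holds for $g=z^p+t$ and for $g=z^3+tz$; see Section 6.

\begin{thm}\label{bubble}
Consider a sequence $(\omega_i,g_i)$ as in Theorem \ref{main}, with fixed constants. Suppose that $g_i(z_i)=0$, $|z_i|\le1$, and $\varepsilon_i:=|\nabla g_i(z_i)|^{1/(k-\gamma)}\to0$. Let $r_i\to0$, and base $(X,r_i^{-2\gamma}\omega_i)$ at $(z_i,0)$. In the pointed Gromov--Hausdorff sense:
\begin{enumerate}
\item If $r_i/\varepsilon_i\to\infty$, these spaces converge to $\C^{n-1}\times\C_\gamma$.
\item If $r_i=\varepsilon_i$, a subsequence converges to a complete Ricci-flat K\"ahler metric on $\C^n$ with cone angle $2\pi\beta$ along $\{w^k=z_1\}$. Its tangent cone at infinity is $\C^{n-1}\times\C_\gamma$.
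\end{enumerate}
Such sequences exist for all $n,k,\beta$.
\end{thm}

\begin{cor}\label{cusp}
Let $n=2$, $5/6<\beta<1$ and $\gamma=2\beta-1$. Suppose that the metrics $\omega_t$ satisfy \textup{(H)} uniformly, and that near a point $o$ they have cone angle $2\pi\beta$ along $w^2=z^3+tz$. As $t\to0$, the spaces $(X,|t|^{-2\gamma/(2-\gamma)}\omega_t,o)$ subconverge to a Calabi--Yau metric on $\C^2$ with cone angle $2\pi\beta$ along $w^2=z$ and tangent cone $\C\times\C_\gamma$ at infinity. At every larger scale tending to zero the limit is $\C\times\C_\gamma$.
\end{cor}

The pair $(\C^n,\{w^k=z_1\})$ is biholomorphic to $\C^n$ with a hyperplane. Since $\gamma<\beta$, the limit metric is nevertheless not $\C^{n-1}\times\C_\beta$. It is a conical counterpart of the metrics of Li \cite{Li}, Sz\'ekelyhidi \cite{Sz} and Conlon and Rochon \cite{CR}.

The same method handles unbranched collisions, with no condition on the relative speeds.

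\begin{thm}\label{sheets}
Suppose that on $U_4$ we have $\Delta=\sum_{j=1}^N(1-\beta_j)\{\delta_j=0\}$, where $\delta_j=w-f_j(z)$, $|f_j|\le1$, the graphs are pairwise disjoint, and $\nu:=\sum(1-\beta_j)<1$. At a point of $U_2\setminus D$ choose $j$ minimizing $|\delta_j|$. Then
\[
\omega\approx\omega_{\Euc}+\prod_l|\delta_l|^{2\beta_l-2}\,i\,d\delta_j\wedge d\bar\delta_j ,
\]
with a constant depending only on $X,\omega_0,\lambda,A,N$ and the angles.

Moreover, consider a sequence of such data with fixed constants, points $|z_i|\le1$, and numbers $r_i\to0$ such that $(f_l-f_1)(z_i)/r_i\to a_l\in\C\cup\{\infty\}$. Put $\ell_i=r_i\prod_l\big(r_i+|f_l-f_1|(z_i)\big)^{\beta_l-1}$. Then $(X,\ell_i^{-2}\omega_i)$, based at $(z_i,f_1(z_i))$, subconverges to the product of $\C^{n-1}$ with a constant multiple of $\prod_{a_l\ne\infty}|w-a_l|^{2\beta_l-2}|dw|^2$.
\end{thm}

The closest earlier work is constructive. De Borbon and Edwards \cite{dBE} built local Calabi--Yau metrics along a fixed cuspidal curve in the unstable range. De Borbon \cite{dB} built complete metrics along affine curves with distinct asymptotic lines, a class that excludes the parabola. Theorem \ref{main} is instead an a priori estimate for every solution, uniform in the divisor.

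Three ingredients come from the case of a fixed divisor. The rough bound by the Chern--Lu inequality is from \cite{JMR,CDS}. Improving it by a local mean value inequality for the unknown metric is the method of \cite{Y}. Proving only lower bounds and finishing with the volume form is as in \cite{DS}. The new point is to estimate a $1$-form that is conormal to all sheets at once. This form is not holomorphic, but its $\db$ can be bounded \emph{linearly} in terms of itself, and only one derivative of it enters the argument.

Section 2 contains the rough bound. Theorem \ref{main} is proved in Section 3, and the estimate of Theorem \ref{sheets} in Section 4. Section 5 identifies the bubbles, Section 6 gives the examples, and Section 7 lists what remains open.

\section{Setting Up and the Rough Bound}

Norms of forms, integrals, distances and balls refer to $\omega$ on $X\setminus D$, unless stated otherwise. Constants $C$ are uniform, while $C_D$ may depend on the individual metric. We write $\avg_B$ for the mean over $B$.

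By (H), $c\approx1$. In a chart, let $\Pi$ denote $|F|^{2\beta-2}$ or $\prod|\delta_l|^{2\beta_l-2}$. The function $\psi+\log\Pi$ has bounded Laplacian and bounded $L^1$ norm, so
\begin{equation}\label{vol}
\omega^n\approx\Pi\,\omega_{\Euc}^n\quad\text{on }U_3 .
\end{equation}

\begin{prop}\label{rough}
We have $\omega\ge C^{-1}\omega_0$. Moreover, $\omega$ is the locally smooth limit on $X\setminus D$ of smooth K\"ahler metrics $\omega^{(j)}\in[\omega_0]$ with $\Ric\omega^{(j)}\ge-C\omega^{(j)}$ and diameter at most $C$.
\end{prop}

\begin{proof}
Put $\lambda_\pm=\max(\pm\lambda,0)$ and $\Psi=\psi+\lambda_+\varphi$. This function is $C\omega_0$-plurisubharmonic, smooth off $D$, and tends to $-\infty$ along $D$. The regularized maximum $\Psi_j$ of $\Psi$ and $-j$ is therefore smooth and $C\omega_0$-plurisubharmonic. By the theorems of Aubin and Yau we can solve
\[
(\omega^{(j)})^n=c_je^{\lambda_-\varphi_j-\Psi_j}\omega_0^n,\qquad\omega^{(j)}=\omega_0+\ddb\varphi_j,\qquad\sup\varphi_j=0 .
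\]
The densities are bounded in $L^{1+1/A}$, so $|\varphi_j|\le C$ by \cite{Ko}. Also $\Ric\omega^{(j)}\ge-\lambda_-\omega^{(j)}-C\omega_0$. The Chern--Lu inequality and the maximum principle, applied to $\log\operatorname{tr}_{\omega^{(j)}}\omega_0-C\varphi_j$, give $\omega^{(j)}\ge C^{-1}\omega_0$. The Ricci bound follows.

By \cite[Theorem 1.1]{FGS}, the diameter of a solution of such an equation is bounded in terms of an $L^q$ bound on $e^{-\Psi_j}$, with $q>1$, and a lower bound on $\ddb\Psi_j$. Off $D$, the equation bounds $\omega^{(j)}$ from above, and Evans--Krylov theory gives smooth subconvergence. The limit is $\omega$ by uniqueness of bounded solutions.
\end{proof}

The divisor has zero capacity, as logarithmic cutoffs show. We let $W^{1,2}$ be the closure of $C_c^\infty(X\setminus D)$. It contains the Lipschitz functions.

\begin{lem}\label{geom}
For $f\in W^{1,2}$ and $r\le1$,
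\[
\|f\|^2_{L^{2n/(n-1)}}\le C\int(|\partial f|^2+f^2),\qquad \operatorname{vol}B(x,r)\approx r^{2n}.
\]
\end{lem}

\begin{proof}
The metrics $\omega^{(j)}$ satisfy a uniform Sobolev inequality, which passes to the limit on $C_c^\infty(X\setminus D)$. It implies the lower volume bound \cite{SC}. Each point of $B(x,r)$ lies in the corresponding $\omega^{(j)}$-ball for large $j$. The upper volume bound therefore follows from Bishop's inequality and Fatou's lemma.
\end{proof}

By Proposition \ref{rough}, $|dz_l|,|dw|\le C$. Fix a small uniform $r_0>0$ such that $B(x,8r_0)\subset U_3$ for all $x\in U_2$.

\section{Uniform Laplacian Estimate}

\subsection{A differential inequality}

Let $L$ be the trivial line bundle on $U_3\setminus D$, with either the constant metric or the metric $\Pi$. Both are flat. Let $E$ be the direct sum of $T^*X\otimes L$ and a trivial Hermitian bundle. Since $\omega$ is Einstein, the mean curvature of $E$ has norm at most $|\lambda|$. Put $\cE(u,\eta)=\operatorname{Re}\int\langle\partial u,\partial\eta\rangle$.

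\begin{lem}\label{bochner}
Let $\sigma$ be a smooth section of $E$ with $|\db\sigma|\le P(1+|\sigma|^2)^{1/2}$, and let $u=\log(1+|\sigma|^2)$. Then, for $0\le\eta\in C_c^\infty(U_3\setminus D)$,
\begin{equation}\label{sub}
\cE(u,\eta)\le\int\big(2P|\partial\eta|+(P^2+|\lambda|)\eta\big).
\end{equation}
Suppose also that $u^2+P^2(1+u)$ is integrable, and that there are cutoffs $\chi_j\to1$, vanishing near $D$, with $\int(1+u^2)|\partial\chi_j|^2\to0$ locally. Then $u\in W^{1,2}_{\rm loc}(U_3)$, and \eqref{sub} holds for all bounded $0\le\eta\in W^{1,2}$ with compact support in $U_3$.
\end{lem}

\begin{proof}
Let $\nabla'$ be the $(1,0)$ part of the Chern connection, and put
\[
Q=1+|\sigma|^2,\qquad a=\langle\nabla'\sigma,\sigma\rangle/Q,\qquad b=\langle\db\sigma,\sigma\rangle/Q,
\]
so that $\partial u=a+\bar b$. By the Bochner--Kodaira formula, $\nabla'^*\nabla'-\db^*\db$ is the mean curvature, up to sign. Apply it to $\sigma$, pair with $\eta\sigma/Q$, and take real parts:
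\[
\int\Big(\operatorname{Re}\langle a-\bar b,\partial\eta\rangle-\eta(|a|^2-|b|^2)+\eta\,\frac{|\nabla'\sigma|^2-|\db\sigma|^2}{Q}\Big)\le|\lambda|\int\eta .
\]
Now $a-\bar b=\partial u-2\bar b$, $|a|^2\le|\nabla'\sigma|^2/Q$ and $|b|\le P$. This gives \eqref{sub}.

For a cutoff $\zeta$, the test function $\zeta^2u$ gives
\begin{equation}\label{cacc}
\int\zeta^2|\partial u|^2\le C\int\Big(u^2|\partial\zeta|^2+\zeta^2\big(P^2(1+u)+u\big)\Big).
\end{equation}
Replacing $\zeta$ by $\chi_j\zeta$ shows that $u\in W^{1,2}_{\rm loc}$. Finally, test \eqref{sub} with $\chi_j\eta$ and let $j\to\infty$.
\end{proof}

The condition on cutoffs holds automatically when $u$ is bounded.

\subsection{Mean value inequalities}

Put $M(x,r)=r^{2-2n}\int_{B(x,r)}P^2$.

\begin{prop}\label{mean}
Let $u$ satisfy all the conclusions of Lemma \ref{bochner}. Let $x\in U_2\setminus D$ and $\delta\le r_0$.
\begin{enumerate}
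\item[(a)] Suppose that $\int_{U_3}\big(u^{2n}+P^2(1+u)\big)\le K$ and $\sum_rM(x,r)^{1/2}\le K$, where $r$ runs over the radii $2^{-j}\cdot8r_0\ge\delta$, $j\ge0$. Then $\avg_{B(x,\delta)}u\le C(K)$.
\item[(b)] If $P=0$, then $\sup_{B(x,\delta/2)}u\le C+C\avg_{B(x,\delta)}u$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (b) is Moser's iteration for $u+1$, using Lemma \ref{geom}.

For (a), write $B=B(x,\delta)$ and $d=d(x,\cdot)$. Let $G\in W^{1,2}$ solve $\cE(G,\eta)+\int G\eta=\avg_B\eta$ for all $\eta$. The Sobolev inequality gives a Gaussian upper bound for the heat kernel of the form $\cE+\|\cdot\|_{L^2}^2$ \cite{Da}. Integrating in time and averaging over $B$, we get
\[
0\le G\le C(d+\delta)^{2-2n}.
\]
Taking $\eta=G$ gives $\int|\partial G|^2\le C\delta^{2-2n}$. Outside $B$ the function $G$ is subharmonic, so Caccioppoli's inequality gives $\int_{r\le d\le2r}|\partial G|^2\le Cr^{2-2n}$ for $r\ge2\delta$.

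Let $\chi$ be a Lipschitz cutoff equal to $1$ on $B(x,r_0)$ and supported in $B(x,2r_0)$. Then
\[
\avg_Bu=\cE(u,\chi G)+\int\chi uG+\operatorname{Re}\int\big(u\langle\partial G,\partial\chi\rangle-G\langle\partial u,\partial\chi\rangle\big).
\]
The second term is bounded because $G$ is bounded in $L^{2n/(2n-1)}$. The third is bounded by \eqref{cacc}. For the first, use \eqref{sub} and decompose $B(x,2r_0)$ into a ball of radius about $\delta$ and dyadic annuli. The piece of outer radius $r$ contributes at most $C\big(M(x,r)^{1/2}+M(x,r)\big)$ to $\int(P|\partial G|+P^2G)$. The remaining terms are bounded, and summing proves (a).
\end{proof}

\subsection{A section adapted to the divisor}

We now take up the situation of Theorem \ref{main}. On $\C^2\setminus\{0\}$, with coordinates $(w,\zeta)$, define
\[
\rho=(|w|^{2k}+|\zeta|^2)^{1/2k},\qquad V=\frac{2w\bar w^k}{k\rho^{2k}},\qquad\theta=dw-V\,d\zeta .
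\]
Under $(w,\zeta)\mapsto(sw,s^k\zeta)$, $s>0$, the function $V$ is homogeneous of degree $1-k$. On the curve $w^k=\zeta$ it equals $1/(kw^{k-1})$, so $\theta$ is conormal to that curve. Write
\[
\db V=V_{\bar w}\,\bar\theta+W\,d\bar\zeta,\qquad W=V_{\bar\zeta}+\bar VV_{\bar w}.
\]
The restriction of $V$ to the curve is holomorphic, so $W$ vanishes there. By homogeneity,
\begin{equation}\label{hom}
|V|\le C\rho^{1-k},\qquad|V_{\bar w}|\le C\rho^{-k},\qquad|W|\le C\rho^{1-3k}|w^k-\zeta| .
\end{equation}

Substitute $\zeta=g(z)$. Then $|F|\le2\rho^k$, and $|dg|\le C|\nabla g|$ by the rough bound. Give $L$ the metric $|F|^{2\beta-2}$, and set
\[
\sigma=(\theta,\tau),\qquad\tau=\rho^{\gamma-k}\nabla g\in\C^{n-1},\qquad|\sigma|^2=|F|^{2\beta-2}|\theta|^2+|\tau|^2 .
\]
The component $\tau$ is included to absorb the term $W$.

\begin{lem}\label{section}
We have $|dw|\le C\rho^\nu|\sigma|$ and $|\db\sigma|\le P|\sigma|$, where $P=C|\nabla g|\rho^{-k}$.
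\end{lem}

\begin{proof}
Since $|F|^{1-\beta}\le C\rho^\nu$ and $\rho^{1-k}|\nabla g|=\rho^\nu|\tau|$,
\[
|dw|+|\partial\rho|\le C\big(|\theta|+\rho^{1-k}|\nabla g|\big)\le C\rho^\nu|\sigma| .
\]
As $\nabla g$ is holomorphic, it follows that
\[
|\db\tau|\le C\rho^{\gamma-k-1}|\nabla g|\,|\partial\rho|\le C|\nabla g|\rho^{-k}|\sigma| .
\]
Next, $\db\theta=-\db V\otimes dg$. By \eqref{hom} and the identity $1-2k+k\beta=\gamma-k$,
\[
|F|^{\beta-1}|\db\theta|\le C|\nabla g|\big(\rho^{-k}|\sigma|+\rho^{1-3k}|F|^\beta|\nabla g|\big)\le C|\nabla g|\rho^{-k}\big(|\sigma|+|\tau|\big).\qedhere
\]
\end{proof}

Let $u=\log(1+|\sigma|^2)$. For $x\in U_2\setminus D$ put $\delta_x=\min(h(x)^\gamma,r_0)$, so that $h(x)\approx\delta_x^{1/\gamma}$. For $\delta_x\le r\le8r_0$, condition $(*)$ gives
\begin{equation}\label{growth}
\sup_{|z-z(x)|\le Cr}|g|\le C\,r^{k/\gamma}\Big((\delta_x/r)^{k/\gamma-1}+r^{p-k/\gamma}\Big).
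\end{equation}

\begin{prop}\label{average}
For $\delta_x\le\delta\le r_0$ we have $\avg_{B(x,\delta)}u\le C$.
\end{prop}

\begin{proof}
\emph{Integrals of $P^2$.} Let $1-\frac1k<\beta'\le\beta$ and $\gamma'=1-k(1-\beta')$. Scaling in $w$ gives
\[
\int_{\C}|\nabla g|^2\rho^{-2k}|F|^{2\beta'-2}\,dA(w)=C|\nabla g|^2|g|^{2\gamma'/k-2}.
\]
The right side is a constant times the Euclidean Laplacian of the subharmonic function $|g|^{2\gamma'/k}$. Its integral over a ball of radius $r$ in $\C^{n-1}$ is therefore at most $Cr^{2n-4}\sup|g|^{2\gamma'/k}$, the supremum being taken on a slightly larger ball.

The ball $B(x,r)$ lies in $\{|z-z(x)|\le Cr\}$. Taking $\beta'=\beta$ and using \eqref{vol} and \eqref{growth}, we obtain
\[
M(x,r)^{1/2}\le C\Big((\delta_x/r)^{k/\gamma-1}+r^{p-k/\gamma}\Big)^{\gamma/k}\qquad(r\ge\delta_x).
\]
Both exponents are positive, so the dyadic sum is bounded.

The rough bound gives $u\le C+C\big|\log|F|\big|$. Hence $\int_{U_3}u^{2n}\le C$ by (H) and H\"older's inequality. Taking $\beta'$ slightly smaller than $\beta$ above gives $\int_{U_3}P^2(1+u)\le C$.

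\emph{Extension across $D$.} Where $|F|/\rho^k$ is small we have $|w|\approx\rho$ and
\[
\theta=\frac{dF}{kw^{k-1}}+O(|F|\rho^{1-2k})\,dg .
\]
The cone condition gives $|dF|\le C_D|F|^{1-\beta}$. Elsewhere $|F|^{\beta-1}\le C\rho^{-\nu}$. Thus $u\le C_D(1+|\log\rho|)$ everywhere, and $u$ is locally bounded away from $\{w=g=0\}$.

Near that set, $F$ and $w$ are part of a coordinate system, because $D$ is smooth. There $u\le C_D(1+|\log|w||)$. For logarithmic cutoffs $\chi_j(|F|)$, the measure $|\partial\chi_j|^2\omega^n$ is at most $C_D|\chi_j'|^2$ times Lebesgue measure. So $\int(1+u^2)|\partial\chi_j|^2\to0$, and Lemma \ref{bochner} and Proposition \ref{mean}(a) apply.
\end{proof}

\subsection{Iteration over the scales}

We do not yet know the shape of the balls $B(x,\delta)$ in the direction of $w$. The next argument determines it.

\begin{prop}\label{dw}
On $B(x,\delta_x/2)$ we have $\rho\le Ch(x)$ and $|dw|\le Ch(x)^\nu$.
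\end{prop}

\begin{proof}
Let $m(\delta)=\sup_{B(x,\delta)}\rho$, for $\delta_x\le\delta\le r_0$. By Lemma \ref{section},
\[
\log\big(1+m(\delta)^{-2\nu}|dw|^2\big)\le C+u\quad\text{on }B(x,\delta).
\]
The left side is bounded and comes from a holomorphic section, so Proposition \ref{mean}(b) applies to it. With Proposition \ref{average} we get
\begin{equation}\label{grad}
|dw|\le Cm(\delta)^\nu\quad\text{on }B(x,\delta/2).
\end{equation}
On this ball, then, $|w|\le|w(x)|+C\delta\,m(\delta)^\nu$. Also $|w(x)|+|g|^{1/k}\le C\delta^{1/\gamma}$ by \eqref{growth}. Since $\gamma+\nu=1$, the quantity $y(\delta)=\delta^{-1/\gamma}m(\delta)$ satisfies
\[
y(\delta/2)\le C\big(1+y(\delta)^\nu\big).
\]
We have $y\le C$ on $[r_0/2,r_0]$, and $\nu<1$. Descending along the radii $2^j\delta_x$ therefore gives $y(\delta_x)\le C$. Now use \eqref{grad} with $\delta=\delta_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
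Fix $x$, and write $h=h(x)$ and $B=B(x,\delta_x/2)$. By \eqref{growth} and Cauchy's estimate, $|\nabla g|\le Ch^{k-\gamma}$ on $B$. With Proposition \ref{dw} this gives $|dF|\le Ch^{k-\gamma}$ on $B$. Hence
\[
u':=\log\big(1+h^{2-2k}|F|^{2\beta-2}|dF|^2\big)\le C+C\log^+(h^k/|F|)\quad\text{on }B .
\]
The ball $B$ lies in $\{|z-z(x)|\le C\delta_x,\ |w|\le Ch\}$. Factor $F$ into $k$ linear factors in $w$ and use H\"older's inequality. Since $k(1-\beta)<1$, we get, uniformly in $z$,
\[
\int_{|w|\le Ch}\big(1+\log^+(h^k/|F|)\big)|F|^{2\beta-2}\,dA(w)\le Ch^{2\gamma}\le C\delta_x^2 .
\]
So $\avg_Bu'\le C$, by \eqref{vol} and Lemma \ref{geom}. The function $u'$ comes from a holomorphic section and is bounded by $C_D$. Proposition \ref{mean}(b) therefore gives $u'(x)\le C$.

A bound $|\xi|^2\le C$ on a $(1,0)$-form means that $i\xi\wedge\bar\xi\le C\omega$. We have thus proved $\Omega\le C\omega$. By the Cauchy--Binet formula,
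\[
\frac{\Omega^n}{\omega_{\Euc}^n}\ge C^{-1}|F|^{2\beta-2}\left[\Big(\frac{|F|}{h^k}\Big)^{2-2\beta}+\Big(\frac{|w|}{h}\Big)^{2k-2}+\frac{|\nabla g|^2}{h^{2k-2\gamma}}\right].
\]
The bracket is bounded below, because $h\approx|F|^{1/k}+|w|+|\nabla g|^{1/(k-\gamma)}$. Thus $\omega^n\le C\Omega^n$ by \eqref{vol}. Together with $\Omega\le C\omega$, this gives $\omega\le C\Omega$.
\end{proof}

\section{Colliding Sheets}

We prove the estimate in Theorem \ref{sheets}. The function $\kappa(s)=s\log(30/s)$ is increasing and concave on $(0,10]$. Since the graphs are disjoint, $\log(4/|f_l-f_j|)$ is a positive harmonic function. The gradient estimate for such functions gives, on $U_3$,
\begin{equation}\label{loglip}
|\nabla(f_l-f_j)|\le C\kappa(|f_l-f_j|)\le C\big(\kappa(|\delta_l|)+\kappa(|\delta_j|)\big).
\end{equation}
Interpolate the conormals with inverse square weights:
\[
\theta=\sum_j\mu_j\,d\delta_j,\qquad\mu_j=\frac{|\delta_j|^{-2}}{\sum_l|\delta_l|^{-2}} .
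\]
Let $s=\min_j|\delta_j|$ and $\Lambda=\log(30/s)$. Since $\mu_l\le s^2/|\delta_l|^2$, we have $\mu_l\kappa(|\delta_l|)\le\kappa(s)$. By \eqref{loglip} and the rough bound,
\begin{equation}\label{near}
|\theta-d\delta_j|\le C\kappa(|\delta_j|)\quad\text{for every }j .
\end{equation}
Differentiating the weights gives
\[
\db\theta=-\sum_j\mu_j\,\frac{d\bar\delta_j}{\bar\delta_j}\otimes(d\delta_j-\theta).
\]
Therefore
\[
|\db\theta|\le C\sum_j\mu_j\big(|\theta|+\kappa(|\delta_j|)\big)\log\frac{30}{|\delta_j|}\le C\big(\Lambda|\theta|+s\Lambda^2\big).
\]

Give $L$ the metric $\Pi$, and take $\sigma=\theta$. Since $\Pi^{1/2}\le s^{-\nu}$ and $\nu<1$, Lemma \ref{bochner} applies with $P=C\Lambda$. By \eqref{near} and the cone condition, $u\le C_D$. Also $u\le C\Lambda$, and every power of $\Lambda$ has uniformly bounded integral by (H). In particular,
\[
M(x,r)\le r^{2-2n}\Big(\int_{U_3} P^{4n}\Big)^{1/2n}\big(\operatorname{vol}B(x,r)\big)^{1-1/2n}\le Cr .
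\]
We may thus let $\delta\to0$ in Proposition \ref{mean}(a), which gives $\Pi|\theta|^2\le C$ on $U_2\setminus D$. By \eqref{near}, $\Pi|d\delta_j|^2\le C$ for the nearest sheet. So $C\omega$ dominates the model. The determinant of the model is at least $\Pi$, and the opposite inequality follows from \eqref{vol}. \qed

\section{The Bubbles}

\subsection{A Liouville theorem}

For a single cone point, statements of the following kind are due to Chen and Wang \cite{CW}; see also \cite{Kl} for Calabi--Yau cones.

\begin{prop}\label{liouville}
Let $\Pi=\prod_j|w-a_j|^{2b_j-2}$, where $0<b_j<1$ and $\gamma:=1-\sum(1-b_j)\in(0,1)$. Let $\omega$ be a Ricci-flat K\"ahler metric on $\C^{n-1}\times(\C\setminus\{a_j\})$, uniformly equivalent to $\sum i\,dz_l\wedge d\bar z_l+\Pi\,i\,dw\wedge d\bar w$. Then $\omega$ is the sum of a constant metric in $z$ and a constant multiple of $\Pi\,i\,dw\wedge d\bar w$.
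\end{prop}

\begin{proof}
Let $\sigma$ be a constant combination of the $dz_l$, a constant combination of the $\partial/\partial z_l$, or $dw$ with the weight $\Pi$. Then $f=|\sigma|^2$ is bounded and $\Delta_\omega f=|\nabla\sigma|^2$. It is weakly subharmonic across the divisor, which has zero capacity.

The model has nonnegative curvature, so it satisfies the doubling and Poincar\'e inequalities, and hence so does $\omega$. For large $r$ the boxes $Q_r=\{|z|<r,\ |w|<r^{1/\gamma}\}$ are comparable to balls. The weak Harnack inequality \cite{SC} gives
\[
\avg_{Q_r}(\sup f-f)\to0 .
\]
A standard cutoff $\chi$ in the variables $z/r$ and $w/r^{1/\gamma}$ has $|\ddb\chi|\le Cr^{-2}$. Integrating $\chi\,\Delta_\omega(f-\sup f)$ by parts then gives $r^2\avg_{Q_r}|\nabla\sigma|^2\to0$.

Let $H$ and $G$ be the Gram matrices of the $dz_l$ and of the $\partial/\partial z_l$. We have shown that $H\le H_\infty$ and $G\le G_\infty$ for constant matrices to which they converge in the mean. By linear algebra,
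\[
G^{-1}=H-\frac{ee^*}{|dw|^2},\qquad e_l=\langle dz_l,dw\rangle .
\]
Regard $e_l$ as a section of the flat line bundle with metric $\Pi$. Then $r^2\avg_{Q_r}|\nabla e_l|^2\to0$. On the circles $|w|\approx r^{1/\gamma}$, which have length about $r$, this bundle has holonomy $e^{\pm2\pi i\gamma}\ne1$. The Poincar\'e inequality on these circles shows that $\Pi|e|^2\to0$ in the mean on the outer half of $Q_r$. Hence $H_\infty=G_\infty^{-1}$, and
\[
H\le H_\infty=G_\infty^{-1}\le G^{-1}\le H .
\]
So $G$ is constant and $e=0$. Finally, $\log(\omega^n/\Pi\,\omega_{\Euc}^n)$ is bounded and pluriharmonic, hence constant.
\end{proof}

\subsection{Convergence of distances}

Below, the rescaled metrics $\omega_i'=\ell_i^{-2}\omega_i$ are written in coordinates $(z',w')$ on domains exhausting $\C^n$. The rescaled models converge off a smooth hypersurface $Y$ to a metric with cone singularities along $Y$. On compact subsets of $\C^n\setminus Y$, the $\omega_i'$ are then uniformly equivalent to the Euclidean metric, and their Einstein constants tend to zero. By Evans--Krylov theory, a subsequence converges smoothly to a Ricci-flat metric $\omega_\infty$, uniformly equivalent to the limit model.

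\begin{lem}\label{GH}
Suppose that the volume forms of $\omega_i'$ are uniformly integrable on compact sets, that $|dz'|\le C$, and that $|dw'|\le C_R(1+|w'|)$ where $|z'|\le R$. Suppose also that $d_i(0,(0,w'))\to0$ uniformly in $i$ as $w'\to0$. Then $\omega_\infty$ defines a complete metric on $\C^n$, and the convergence holds in the pointed Gromov--Hausdorff sense.
\end{lem}

\begin{proof}
The gradient bounds confine balls of a fixed radius to a fixed compact set, also in the limit. By uniform integrability and Lemma \ref{geom}, for each $\epsilon>0$ some compact set $K\subset\C^n\setminus Y$ is $\epsilon$-dense in these balls for all large $i$. It remains to prove that $d_i\to d_\infty$ on $K$. Smooth convergence gives $\limsup d_i\le d_\infty$.

Fix $x,y\in K$ and put $T=d_\infty(x,y)$. Let $f=\chi\cdot(T-d_\infty(x,\cdot))_+$. Here $\chi$ vanishes near $Y$, equals $1$ near $x$ and $y$, and has $\int|d\chi|$ as small as we wish on the support of the second factor. Then $f$ has compact support off $Y$, and $|df|_{\omega_i'}\le1+o(1)+C|d\chi|$ on that support.

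Apply the segment inequality of Cheeger and Colding \cite[Theorem 2.11]{CC} to the smooth approximations of $\omega_i'$ from Proposition \ref{rough}. It gives a minimizing geodesic between the $\epsilon$-balls about $x$ and $y$ along which the error term has integral at most $C_{\epsilon,T}\int|d\chi|$. Integrate $df$ along this geodesic. The distance from $x$ to $y$ in the approximations has upper limit at most $d_i(x,y)$, so
\[
T\le\liminf d_i(x,y)+C\epsilon+C_{\epsilon,T}\int|d\chi| .
\]
Let first $\int|d\chi|$ and then $\epsilon$ tend to zero.
\end{proof}

\subsection{Identification of the limits}

\begin{proof}[Proof of Theorem \ref{bubble}]
Put $z=z_i+r_i^\gamma z'$, $w=r_iw'$ and $\ell_i=r_i^\gamma$. The divisor becomes $w'^k=\hat g_i(z')$, where $\hat g_i=r_i^{-k}g_i$. By $(*)$,
\[
|\hat g_i(z')|\le A\big((\varepsilon_i/r_i)^{k-\gamma}|z'|+r_i^{p\gamma-k}|z'|^p\big),\qquad|\nabla\hat g_i(0)|=(\varepsilon_i/r_i)^{k-\gamma}.
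\]
In case (1), $\hat g_i\to0$. In case (2), a subsequence converges to a linear function with unit gradient, which we may take to be $z_1'$.

The last two terms of $\Omega$ keep their form under the rescaling, and $\ell_i^{-2}\omega_{\Euc}$ tends to the flat metric $\omega_{z'}$ in the variables $z'$. The hypotheses of Lemma \ref{GH} now follow from Theorem \ref{main}. Indeed, $|dw'|\le Ch^\nu$, the volume densities are bounded in $L^q_{\rm loc}$ for some $q>1$, and the length element on $\{z'=0\}$ is at most $C|w'|^{-\nu}|dw'|$.

In case (1), the limit model is equivalent to $\omega_{z'}+|w'|^{-2\nu}i\,dw'\wedge d\bar w'$. By Proposition \ref{liouville}, every subsequential limit is $\C^{n-1}\times\C_\gamma$.

In case (2), dropping the primes, we obtain a complete Ricci-flat metric with
\[
\omega_\infty\approx\omega_z+h^{-2\nu}i\,dw\wedge d\bar w+h^{2-2k}|F|^{2\beta-2}i\,dF\wedge d\bar F ,
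\]
where $F=w^k-z_1$ and $h=1+|w|+|z_1|^{1/k}$. It has cone angle $2\pi\beta$ along $F=0$. By a diagonal argument, each of its tangent cones at infinity is a limit as in case (1). The existence of sequences is shown in Section 6.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{sheets}]
Put $z=z_i+\ell_iz'$ and $w=f_1(z)+r_iw'$. We have $\ell_i\le r_i^{1-\nu}$ and $r_i/\ell_i\to0$. Let $q=f_l-f_1$, with $l\ne1$. By \eqref{loglip}, on $|z'|\le R$ the function $\log q$ varies by at most $C_R\ell_i\log(30/|q(z_i)|)$.

If $|q(z_i)|\ge r_i^2$, it follows that $q/q(z_i)\to1$. Otherwise $q/r_i\to0$. In both cases $q/r_i\to a_l$ locally uniformly. The rescaled models therefore converge, up to uniform equivalence, to the product in the statement.

We check the hypotheses of Lemma \ref{GH}. For the nearest sheet, the estimate of Section 4 gives $|d\delta_j|_{\omega_i'}/r_i\le C_R(1+|w'|)^\nu$. Also $|f_j-f_1|\le2r_i|w'|$, so \eqref{loglip} gives $|d(f_j-f_1)|_{\omega_i'}/r_i\le C(1+|w'|)$. This bounds $|dw'|$. The conditions on the volume and on the fibre $\{z'=0\}$ hold because $\nu<1$. Proposition \ref{liouville} identifies the limit.
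\end{proof}

\section{Degenerating Families}

\emph{Multiple hypersurfaces.} Let $s$ and $f$ be sections of a line bundle and of its $k$-th power. Suppose that $\{s=0\}$ is smooth and that $\{f=0\}$ meets it transversally. Let $D_t=\{s^k=tf\}$. Near a point of $\{s=0\}$ we may choose a frame and coordinates in which $s=w$, and $f=z_1$ or $f=1+z_1$. Then $g=tf$ is affine, so $(*)$ holds for every $p$. Away from $\{s=0\}$, the rough bound and the volume form give $\omega_t\approx\omega_0$. Thus, under (H), Theorem \ref{main} describes $\omega_t$ on all of $X$, uniformly as $t\to0$.

In particular, take $X=\mathbb P^n$ with $s$ and $f$ general and $\nu\deg s>n+1$. Then $K_X+(1-\beta)D_t$ is ample, and the metrics exist with $\lambda=-1$ \cite{GP}. The limit divisor $\nu\{s=0\}$ is klt, so (H) holds uniformly. At a point of $\{s=f=0\}$ we obtain the sequences required in Theorem \ref{bubble}.

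\emph{Smoothings of cusps.} Let $n=2$, and let $g$ be a monic polynomial of degree $p$ whose distinct roots satisfy $|a_i-a_j|\ge c_0\max|a_l|$. We claim that $(*)$ holds with a constant depending only on $p$ and $c_0$.

The condition is scale invariant, so assume that $\max|a_l|=1$. Put $R=1+|z|$ and $r=|z'-z|$. By compactness, $R^p\le C(|g(z)|+R|\nabla g(z)|)$. The Taylor term of order $j\ge2$ at $z$ is at most $CR^{p-j}r^j$. If $r\ge R$, this is at most $Cr^p$. If $r\le R$, it is at most $CR^{p-1}r\le C(|g(z)|+r|\nabla g(z)|)$. This proves the claim.

The claim covers $z^p+t$ and $z^3+tz$. For $k=2$ and $p=3$, the inequality $p>k/\gamma$ reads $\beta>5/6$. For $g=z^3+tz$ at the origin, $\varepsilon=|t|^{1/(2-\gamma)}$. Corollary \ref{cusp} now follows from Theorem \ref{bubble}, after a fixed rescaling of the chart.

\section{Further Questions}

The convergence in Theorem \ref{bubble}(2) is along subsequences. We have not proved that the limit metric is unique up to scaling and automorphisms of the pair $(\C^n,\{w^k=z_1\})$, although this seems likely.

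The inequality $p>k/\gamma$ is what makes the dyadic sum in Proposition \ref{average} converge. At the semistable angle $p=k/\gamma$, that sum grows like the number of scales. For smaller angles, and for smoothings of nodes, a different model is needed. It would be interesting to know whether a linear inequality as in Lemma \ref{section} exists in those cases.

\end{document}
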